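\documentclass[12pt]{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb C}
\def\PP{\mathcal P}
\def\HH{\mathcal H}
\def\RE{\operatorname{Re}}
\def\IM{\operatorname{Im}}

\title[Uniform asymptotics of Bergman kernels]{Uniform asymptotics of Bergman kernels on domains with support functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider pseudoconvex domains of finite type in $\C^n$ that have holomorphic support functions. We show that the Bergman kernel on the diagonal equals a quotient of two moment determinants of bounded size, up to a relative error that is arbitrarily small and uniform up to the boundary. When the boundary is real analytic, this gives exact power-logarithm asymptotics along every analytic arc, however tangential. For smooth domains defined by sums of squares of polynomials we deduce that the Bergman distance is Gromov hyperbolic, and we show that the Kobayashi distance need not be.
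\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain of finite type that can be touched from outside by complex hypersurfaces. We prove that its Bergman kernel and metric at a point $z$ are determined, to any prescribed accuracy, by finitely many moments of an explicit neighbourhood of $z$. The number of moments does not depend on $z$. This Introduction fixes the notation, reviews earlier work and states the theorems.

\subsection{Bergman kernels and minimum integrals}

Let $\mathcal A^2(\Omega)$ be the space of holomorphic functions on an open set $\Omega$ that are square integrable for Lebesgue measure $dV$. The Bergman kernel on the diagonal is
\[
B_\Omega(z)=\sup\bigl\{|f(z)|^2: f\in\mathcal A^2(\Omega),\ \|f\|\le1\bigr\}.
\]
Let $\PP_N$ be the space of holomorphic polynomials of degree at most $N$. For a set $E$ of positive measure put
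\[
B^N_E(z)=\sup\Bigl\{|P(z)|^2:P\in\PP_N,\ \int_E|P|^2\,dV\le1\Bigr\}.
\]
For bounded $E$, Cramer's rule gives
\begin{equation}\label{det}
B_E^N(z)=\frac{\det(m_{\alpha\beta})_{1\le|\alpha|,|\beta|\le N}}{\det(m_{\alpha\beta})_{0\le|\alpha|,|\beta|\le N}},\qquad
m_{\alpha\beta}=\int_E(\zeta-z)^\alpha\,\overline{(\zeta-z)^\beta}\,dV(\zeta).
\end{equation}
In particular $B^0_E=1/V(E)$.

To treat derivatives as well, fix $z$ and an integer $k\geq0$. For $J\in\PP_k$ let
\[
I_\Omega(J)=\inf\bigl\{\|f\|^2:f\in\mathcal A^2(\Omega),\ f-J=O(|\zeta-z|^{k+1})\bigr\}.
\]
Define $I_E^N(J)$ in the same way, with $f\in\PP_N$ and the integral taken over $E$. For $k=0$ we have $I_\Omega(1)=1/B_\Omega(z)$. The Bergman metric $b_\Omega(z;\xi)^2$ is the Levi form of $\log B_\Omega$. Taking $k=1$, it satisfies
\begin{equation}\label{metric}
b_\Omega(z;\xi)^{-2}=B_\Omega(z)\,\min\{I_\Omega(J):J(z)=0,\ dJ(\xi)=1\}.
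\end{equation}
The same identities hold for $B^N_E$ and $I^N_E$ when $E$ is held fixed.

Our subject is the following problem.
\begin{quote}
\emph{Can $B_\Omega(z)$ be computed from finitely many geometric quantities, uniformly as $z$ approaches the boundary in an arbitrary way?}
\end{quote}
H\"ormander \cite{Ho} and Fefferman \cite{Fe} settled the strongly pseudoconvex case. Uniform two-sided estimates are known for finite type in $\C^2$ \cite{Ca89,NRSW}, for convex and $\C$-convex domains \cite{Mc,NPZ}, and for geometrically separated domains \cite{CD}. In each of these cases $1/B_\Omega(z)$ is comparable to the volume of a polydisc in suitable coordinates.

This description already fails for sums of squares of monomials in $\C^3$, where Herbort \cite{He83} found logarithmic factors. For non-tangential approach to a single point there are precise results by Boas, Straube and Yu \cite{BSY}, Kamimoto \cite{Ka}, and Chen and Lee \cite{CL}. Nagel and Pramanik \cite{NP14,NP20} have pursued \emph{uniform} estimates for domains defined by monomials. They reduce ``complex monomial balls'' to Reinhardt domains by monomial changes of variables. To our knowledge no sharp uniform estimate was known for general sums of squares.

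\subsection{Support functions and balls}
Write $\delta(z)=\operatorname{dist}(z,\partial\Omega)$ and
\[
\Sigma=\{w\in\C:\RE w+|\IM w|>0\}=\{w\neq0:|\arg w|<3\pi/4\}.
\]

\begin{definition}\label{def}\quad
\begin{enumerate}[(a)]
\item $\HH_d(\Omega)$ is the set of $h\in\PP_d$ with $h(\Omega)\subset\Sigma$. For $z\in\Omega$ and $R>1$,
\[
E_{d,R}(\Omega,z)=\bigl\{\zeta\in\Omega:R^{-1}\le|h(\zeta)/h(z)|\le R\text{ for all }h\in\HH_d(\Omega)\bigr\}.
\]
\item $\Omega$ has \emph{polynomial supports of degree $d$} if every boundary point is a zero of some $h\in\HH_d(\Omega)$.
\item $\Omega$ has \emph{support functions near} $p\in\partial\Omega$ if there are a neighbourhood $U$ of $p$ and a uniformly bounded family of holomorphic functions $s_q$ on $U$, $q\in\partial\Omega\cap U$, such that
\[
s_q(q)=0,\qquad |\partial s_q(q)|=1,\qquad s_q\ne0\text{ on }\Omega\cap U.
\]
\end{enumerate}
\end{definition}

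No regularity in $q$ is required in (c). Condition (b) holds for the preimage of any convex domain under a polynomial map of degree $d$. Condition (c) holds for smooth lineally convex domains and for smooth domains defined by sums of squares of holomorphic functions; see Section \ref{examples}.

\subsection{Bergman kernel estimates}
Put $\theta_R=(\sqrt R-1)/(\sqrt R+1)$. The first result needs no smoothness.

\begin{theorem}\label{global}
Given $n,d,k$ and $R>1$, there are $C,c,N_0>0$ with the following property. Let $\Omega\subset\C^n$ be a bounded pseudoconvex open set with polynomial supports of degree $d$. Let $z\in\Omega$ and $E=E_{d,R}(\Omega,z)$. Then
\begin{equation}\label{main1}
\theta_R^{2(n+k)}\,I_\Omega(J)\le I_E^N(J)\le(1+Ce^{-cN})\,I_\Omega(J),\qquad J\in\PP_k,\quad N\ge N_0.
\end{equation}
\end{theorem}

Our main theorem is its counterpart at points of finite type.

\begin{theorem}\label{local}
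Let $\Omega\subset\C^n$ be a bounded pseudoconvex domain. Suppose that near $p\in\partial\Omega$ it is smooth, of finite D'Angelo type, and has support functions. Then there is an integer $d$ such that the following holds. Given $k$ and $R>1$, set
\[
\Omega_z=\{\zeta\in\Omega:|\zeta-z|<\delta(z)^{3/d}\},\qquad E(z)=E_{d,R}(\Omega_z,z).
\]
There are $C,c,N_0>0$ such that for all $z\in\Omega$ sufficiently near $p$, all $J\in\PP_k$ and all $N\geq N_0$,
\begin{equation}\label{main2}
\bigl(1-C\delta(z)^c\bigr)\theta_R^{2(n+k)}\,I_\Omega(J)\le I^N_{E(z)}(J)\le(1+Ce^{-cN})\,I_\Omega(J).
\end{equation}
In particular, for every $\varepsilon>0$ there are $R$ and $N$ such that
\[
\bigl|B_\Omega(z)/B^N_{E(z)}(z)-1\bigr|\le\varepsilon
\]
for all $z\in\Omega$ in a neighbourhood of $p$, and likewise for the Bergman metric.
\end{theorem}

\subsection{Boundary asymptotics}
Call a function \emph{constructible} if it is a polynomial in globally subanalytic functions and logarithms of positive globally subanalytic functions.

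\begin{theorem}\label{arcs}
In Theorem \ref{local}, suppose that $\partial\Omega$ is real analytic near $p$.
\begin{enumerate}[(a)]
\item Near $p$, the kernel $B_\Omega$ is comparable to a quotient of two constructible functions.
\item Let $\gamma:[0,1]\to\C^n$ be real analytic, with $\gamma(0)=p$ and $\gamma(t)\in\Omega$ for $t>0$. Then there are $\alpha\in\mathbb Q$ and $m\in\mathbb Z$ such that
\[
\lim_{t\to0^+}t^{\alpha}\bigl(\log(1/t)\bigr)^{m}B_\Omega(\gamma(t))
\]
exists, and is finite and positive. The same is true of $b_\Omega(\gamma(t);\xi(t))^2$ for every real analytic vector field $\xi\not\equiv0$ along $\gamma$.
\end{enumerate}
\end{theorem}

\subsection{Sums of squares}
Let $F:\C^n\to\C^M$ be a polynomial map of degree at most $d$ such that $\Omega=\{|F|<1\}$ is bounded. Put
\begin{gather*}
\Delta(z,w)=|1-\langle F(z),F(w)\rangle|,\qquad \sigma(z)=1-|F(z)|^2,\\
T_A(z)=\{\zeta\in\Omega:\Delta(\zeta,z)\le A\sigma(z)\},\qquad
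\Lambda(z,w)=\inf_\Gamma\,\sup_{x,y\in\Gamma}\Delta(x,y).
\end{gather*}
Here $\langle\cdot,\cdot\rangle$ is the Hermitian product, and $\Gamma$ runs over the paths in $\Omega$ from $z$ to $w$. We write $\approx$ for two-sided bounds.

\begin{theorem}\label{squares}\quad
\begin{enumerate}[(a)]
\item With $N=d(n+1)$ we have $B_\Omega(z)\approx B^N_{T_2(z)}(z)$ for all $z\in\Omega$. The constants depend only on $n$.
\item Suppose that $\Omega$ is connected and $\nabla\sigma\neq0$ on $\partial\Omega$. Then the Bergman distance is Gromov hyperbolic, and
\begin{equation}\label{dist}
1+\operatorname{dist}_B(z,w)\approx1+\log\frac{\Lambda(z,w)}{\sqrt{\sigma(z)\sigma(w)}}.
\end{equation}
\end{enumerate}
\end{theorem}

Theorems \ref{global}--\ref{squares} are proved in Section \ref{proofs}.

\medskip\noindent\emph{Remarks:}
\begin{enumerate}[1.]
\item Kohn and Nirenberg \cite{KN} found points of finite type that have no support function. Theorem \ref{local} does not cover such points, so the problem for completely general domains of finite type is not settled here.
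\item The Kobayashi distance is Gromov hyperbolic on strongly pseudoconvex domains \cite{BB}, and on domains of finite type that are convex \cite{Zi}, $\C$-convex \cite{Sa} or two-dimensional \cite{Fi}. Proposition \ref{kob} shows that this fails on one of the domains in Theorem \ref{squares}(b). Thus finite type alone does not suffice. We know of no earlier example.
\item Two ingredients are borrowed. Localization to sublevel sets of the Green function comes from Herbort \cite{He99} and B\l ocki \cite{Bl}, and in sharp form from \cite{BL,Gu}. The construction of polynomials by H\"ormander's estimate with weights of logarithmic growth is classical. We choose both weights from the support functions, and this is what makes the constants independent of the point.
\end{enumerate}

\subsection{A simple example}
Following \cite{NP20}, let
\[
\Omega=\{z\in\C^2:|z_1|<r_1,\ |z_2|<r_2,\ |z_1z_2-1|<r_3\},\qquad r_1,r_2\geq2,\quad r_3\le\tfrac12.
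\]
In the coordinates $(z_1z_2,z_2)$ this domain lies between two products of a disc and an annulus. The disc has radius $r_3$. The annuli have outer radius $r_2$ and inner radii $3/(2r_1)$ and $1/(2r_1)$. The Laurent series for the kernel of an annulus gives
\[
B_\Omega\bigl((1,1)\bigr)\approx\frac1{r_3^2}\Bigl(\frac1{\log(r_1r_2)}+\frac1{r_1^2}+\frac1{r_2^2}\Bigr)
\approx\frac1{\|1\|^2}+\frac1{\|z_1\|^2}+\frac1{\|z_2\|^2}.
\]
(This corrects the last display of \cite{NP20}.) The volume accounts only for the first term, which is negligible when $r_2=2$ and $r_1\to\infty$. Polynomials of degree one give the right size for all values of the parameters.

\section{Sublevel sets of the Green function}

Let $\Omega$ be a bounded pseudoconvex open set and $z\in\Omega$. The pluricomplex Green function $g_z$ is the supremum of the plurisubharmonic functions $u\le0$ on $\Omega$ with $u(\zeta)\le\log|\zeta-z|+O(1)$ near $z$. We call such $u$ \emph{competitors}.

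\begin{proposition}\label{green}
For $t\geq0$ and $J\in\PP_k$ we have $I_\Omega(J)\le e^{2(n+k)t}I_{\{g_z<-t\}}(J)$.
\end{proposition}

This is known; for $k=0$ see \cite{BL}. In general it follows from Guan's concavity theorem \cite{Gu}, which we recall. Let $\varphi$ be negative and plurisubharmonic on a pseudoconvex domain, with $\varphi(z)=-\infty$. Let $M(s)$ be the least squared $L^2$ norm of a holomorphic function on $\{\varphi<-s\}$ that agrees with a given germ modulo the multiplier ideal of $\varphi$ at $z$. If $M(0)<\infty$, then $M(-\log r)$ is concave on $(0,1]$, and so $M(0)\le e^sM(s)$. We apply this on the component of $z$ with $\varphi=2(n+k)g_z$. Its multiplier ideal consists of the germs that are $O(|\zeta-z|^{k+1})$.

\begin{lemma}\label{sector}
If $h:\Omega\to\Sigma$ is holomorphic, then
\[
u_h=\log\left|\frac{\sqrt h-\sqrt{h(z)}}{\sqrt h+\overline{\sqrt{h(z)}}}\right|
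\]
is a competitor, and $u_h(\zeta)\geq\log\theta_R$ whenever $|h(\zeta)/h(z)|\notin[1/R,R]$. Consequently
\[
\{g_z<\log\theta_R\}\subset E_{d,R}(\Omega,z).
\]
\end{lemma}

\begin{proof}
Since $\RE\sqrt h>0$, the quotient maps $\Omega$ into the unit disc, and it vanishes at $z$. Its modulus at $\zeta$ is at least $|x-1|/(x+1)$, where $x=|h(\zeta)/h(z)|^{1/2}$.
\end{proof}

\section{Polynomial approximation}

We use H\"ormander's estimate in the following form \cite[Appendix]{Bl}. Let $\varphi$ be plurisubharmonic on $\C^n$. Let $v$ be a smooth $\bar\partial$-closed $(0,1)$-form with $i\bar v\wedge v\le H\,i\partial\bar\partial\varphi$, where $H\ge0$ is locally bounded. Then $\bar\partial u=v$ has a solution with $\int|u|^2e^{-\varphi}dV\le\int He^{-\varphi}dV$.

\begin{lemma}\label{approx}
Let $\Omega\subsetneq\C^n$ be open and $z\in\Omega$. Let $G:\C^n\to\C^M$ be a polynomial map of degree at most $D$ with $|G(z)|\le1$ and $|G|\geq4$ on $\partial\Omega$. For every $f\in\mathcal A^2(\Omega)$ and every integer $m\ge0$ there is $P\in\PP_{D(m+n+k+1)}$ such that $P-f=O(|\zeta-z|^{k+1})$ and
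\begin{enumerate}[(a)]
\item $\displaystyle\int_{\Omega\cap\{|G|\le1\}}|P-f|^2dV\le C4^{-m}\|f\|^2$;
\item $\displaystyle\int_{\{|G|\le A\}}|P|^2dV\le CA^{2(m+n+k+1)}\|f\|^2$ for all $A\geq1$.
\end{enumerate}
The constant $C$ depends only on $n$ and $k$.
\end{lemma}

\begin{proof}
Fix a smooth $\chi_0:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,4]$ and to $0$ on $[9,\infty)$, and put $\chi=\chi_0(|G|^2)$. Then $\chi f$ vanishes near $\partial\Omega$, so it extends by zero to a smooth function on $\C^n$. The form $v=\bar\partial(\chi f)$ is supported in the closed set $S=\Omega\cap\{2\le|G|\le3\}$. Let
\[
\varphi=2m\log^+|G|+2(n+k)\log|G-G(z)|+\log(1+|G|^2).
\]
Each term is plurisubharmonic, and the last has Levi form at least $(1+|G|^2)^{-2}|dG|^2$. Hence we may take $H=C|f|^2$ on $S$ and $H=0$ elsewhere, with an absolute constant $C$. Since $e^{-\varphi}\le4^{-m}$ on $S$, we obtain $u$ with $\bar\partial u=v$ and
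\begin{equation}\label{hor}
\int_{\C^n}|u|^2e^{-\varphi}dV\le C4^{-m}\|f\|^2.
\end{equation}

The function $P=\chi f-u$ is entire. At infinity $e^\varphi=O(|\zeta|^{2D(m+n+k+1)})$, so $P$ is a polynomial of at most the stated degree. Near $z$ the function $u=f-P$ is holomorphic, and $e^{-\varphi}$ is at least a positive multiple of $|\zeta-z|^{-2(n+k)}$. So \eqref{hor} forces $u=O(|\zeta-z|^{k+1})$.

Finally, $e^\varphi\le CA^{2(m+n+k+1)}$ on $\{|G|\le A\}$. With \eqref{hor} this gives (b), and for $A=1$ it gives (a).
\end{proof}

The next result builds $G$ from the polynomials in $\HH_d(\Omega)$. They need only be small at boundary points.

\begin{proposition}\label{key}
Let $\Omega$ be bounded and pseudoconvex, let $z\in\Omega$, and let $R>1$. Suppose that for every $q\in\partial\Omega$ there is $h\in\HH_d(\Omega)$ with
\begin{equation}\label{almost}
|h(q)|\le|h(z)|/(2R).
\end{equation}
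Then \eqref{main1} holds for $E=E_{d,R}(\Omega,z)$, with $C,c,N_0$ depending only on $n,d,k,R$.
\end{proposition}

\begin{proof}
The left inequality follows from Proposition \ref{green} and Lemma \ref{sector}, because a polynomial can be restricted to $\{g_z<\log\theta_R\}\subset E$.

For the right inequality, consider the compact sets
\[
K_1=\overline\Sigma\cap\{1/R\le|w|\le R\},\qquad K_2=\{|w|\le1/(2R)\}.
\]
They are disjoint, and their union has connected complement. By Runge's theorem there is a polynomial $Q$ with $|Q|\le1$ on $K_1$ and $|Q|\geq2$ on $K_2$. Its degree $l$ depends only on $R$. The number $M=\dim\PP_{jld}$ grows polynomially in $j$, so we can fix $j=j(n,d,R)$ with $2^j\geq4M$. Put $D=jld$.

The set $E$ is a bounded neighbourhood of $z$, so $\sup_E|\cdot|$ is a norm on $\PP_D$. Choose an Auerbach basis $e_1,\dots,e_M$ for it, that is, a basis of unit vectors whose coordinate functionals have norm one. Let $G=M^{-1/2}(e_1,\dots,e_M)$. Then $|G|\le1$ on $E$, and
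\begin{equation}\label{auer}
|P(\zeta)|\le M\,|G(\zeta)|\,\sup_E|P|,\qquad P\in\PP_D,\quad\zeta\in\C^n.
\end{equation}
Given $q\in\partial\Omega$, take $h$ as in \eqref{almost}. The function $h/|h(z)|$ maps $E$ into $K_1$ and $q$ into $K_2$. Applying \eqref{auer} to $Q(h/|h(z)|)^j$ gives $|G(q)|\geq2^j/M\geq4$.

Now apply Lemma \ref{approx} to a minimizer $f$ for $I_\Omega(J)$, with $m$ the largest integer such that $D(m+n+k+1)\le N$. Part (a) gives $I_E^N(J)\le(1+C2^{-m})^2I_\Omega(J)$.
\end{proof}

\section{Points of finite type}\label{finite}

In this section $\Omega$ and $p$ satisfy the hypotheses of Theorem \ref{local}.

\begin{lemma}\label{graph}
There is a ball $U_0$ about $p$ with the following property. For every $q\in\partial\Omega$ sufficiently near $p$ there is a holomorphic function $h_q$ on $U_0$, bounded uniformly in $q$, such that
\[
h_q(q)=0,\qquad h_q(\zeta)\in\Sigma\quad\text{and}\quad|h_q(\zeta)|\geq\delta(\zeta)\quad\text{for }\zeta\in\Omega\cap U_0.
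\]
\end{lemma}

\begin{proof}
Choose unitary coordinates centred at $p$ so that, in a small box contained in $U$, the domain is given by $\RE\zeta_n>\phi(\zeta',\IM\zeta_n)$, with $\nabla\phi(0)=0$ and $|\nabla\phi|\le1$. The zero set of $s_q$ is smooth at $q$ and avoids $\Omega$, so it is tangent to $\partial\Omega$ there. Hence $|\partial s_q/\partial\zeta_n(q)|\geq1/2$ for $q$ near $p$.

By Cauchy's estimates and the implicit function theorem, this zero set contains a graph $\zeta_n=\gamma_q(\zeta')$ through $q$, lying in the box, over a ball $|\zeta'|<b$ with $b$ independent of $q$. Put $h_q=\zeta_n-\gamma_q(\zeta')$. The point $(\zeta',\gamma_q(\zeta'))$ is not in $\Omega$. For $\zeta\in\Omega$ near $p$ this gives $|h_q(\zeta)|\geq\delta(\zeta)$, and also
\[
\RE h_q(\zeta)>\phi(\zeta',\IM\zeta_n)-\phi(\zeta',\IM\gamma_q(\zeta'))\geq-|\IM h_q(\zeta)|.\qedhere
\]
\end{proof}

Finite type enters only through the following theorem of Catlin \cite{Ca87}. After shrinking $U_0$, there are $\epsilon_0,c_0>0$ such that for every small $\eta>0$ there is a smooth plurisubharmonic function $\lambda_\eta:\Omega\cap U_0\to[-1,0]$ whose Levi form is at least $c_0\eta^{-2\epsilon_0}|\xi|^2$ on
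\[
S_\eta=\{\zeta\in\Omega\cap U_0:\delta(\zeta)<\eta\}.
\]
We fix an integer $d>6/\epsilon_0$. For $z\in\Omega$ near $p$ we write $\delta=\delta(z)$ and $\rho=\delta^{3/d}$.

\begin{lemma}\label{small}
There are $C,c>0$ such that $g_z\geq-C\delta^c$ on $\Omega\setminus\Omega_z$ for all $z$ near $p$.
\end{lemma}

\begin{proof}
Let $\eta=\delta^{1/2}$ and $\kappa=C_1(\delta^{\epsilon_0-6/d}+\delta^{1/4})$, where $C_1$ is a large constant. Fix a function $\ell\le0$ on $\C^n$ that is smooth away from $0$, equals $\log|\zeta|$ near $0$, and vanishes for $|\zeta|\geq1$. The Levi form of $\ell((\zeta-z)/\rho)$ is at least $-C\rho^{-2}|\xi|^2$. Therefore
\[
u_1(\zeta)=\ell\bigl((\zeta-z)/\rho\bigr)+\kappa\lambda_\eta(\zeta)-\kappa
\]
is plurisubharmonic on $S_\eta$. It satisfies $u_1\le-\kappa$, and $u_1\geq-2\kappa$ outside $\Omega_z$.

Let $q$ be the boundary point nearest to $z$. Let $u_2=u_{h_q}$ be the function of Lemma \ref{sector} on $\Omega\cap U_0$. We have $|h_q(z)|\le C\delta$, so $|h_q(\zeta)/h_q(z)|\geq c\delta^{-1/2}$ wherever $\delta(\zeta)\geq\eta/2$. At those points $u_2\geq-C\delta^{1/4}\geq-\kappa$.

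Define $\psi=\max(u_1,u_2)$ on $S_\eta$, and $\psi=u_2$ on the rest of $\Omega\cap U_0$. By the last estimate $\psi$ is plurisubharmonic. It is nonpositive, it is at most $\log|\zeta-z|+O(1)$ near $z$, and it is at least $-2\kappa$ outside $\Omega_z$.

It remains to extend $\psi$ to $\Omega$. Let $2a$ be the radius of $U_0$, and put $v=4\kappa(|\zeta-p|^2/a^2-1)$. For $z$ near $p$ we have $v<\psi$ near $|\zeta-p|=a/2$, and $v\geq\psi$ for $a\le|\zeta-p|<2a$. Use $\psi$ on $|\zeta-p|\le a/2$, use $\max(\psi,v)$ on the rest of $\Omega\cap U_0$, and use $v$ elsewhere. The resulting function is plurisubharmonic on $\Omega$ and is at most $C\kappa$. Subtracting $C\kappa$ gives a competitor that is at least $-C'\kappa$ outside $\Omega_z$.
\end{proof}

\begin{lemma}\label{taylor}
If $z$ is near $p$, then for each $q\in\partial\Omega_z$ there is $h\in\HH_d(\Omega_z)$ with $|h(q)|\le4\delta\,|h(z)|$.
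\end{lemma}

\begin{proof}
If $|q-z|=\rho$, take $h(\zeta)=\langle q-\zeta,q-z\rangle$. Otherwise $q\in\partial\Omega$. Let $T$ be the Taylor polynomial of degree $d$ of $h_q$ at $z$, so that $|T-h_q|\le C\rho^{d+1}\le C\delta^3$ on $\overline{\Omega_z}$. Put $h=T+\delta^2$. On $\Omega_z$,
\[
\RE h+|\IM h|\geq\RE h_q+|\IM h_q|+\delta^2-2C\delta^3>0.
\]
Moreover $|h(q)|\le2\delta^2$ and $|h(z)|\geq\delta-\delta^2\geq\delta/2$.
\end{proof}

\section{Proofs of Theorems \ref{global}, \ref{local}, \ref{arcs} and \ref{squares}}\label{proofs}

\subsection{Proofs of Theorems \ref{global} and \ref{local}}
Theorem \ref{global} is the case $h(q)=0$ of Proposition \ref{key}.

For Theorem \ref{local}, take $d$ as in Section \ref{finite}. Lemma \ref{small} and Proposition \ref{green} give
\[
I_{\Omega_z}(J)\le I_\Omega(J)\le e^{C\delta^c}I_{\Omega_z}(J).
\]
By Lemma \ref{taylor}, the pseudoconvex set $\Omega_z$ satisfies \eqref{almost} as soon as $8R\delta\le1$. Applying Proposition \ref{key} to $\Omega_z$ gives \eqref{main2}. For the last assertion choose first $R$, then $N$, then the neighbourhood of $p$, and use \eqref{metric}. \qed

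\subsection{Proof of Theorem \ref{arcs}}
\emph{Part (a).} The intersection of $\Omega$ with a small ball about $p$ is globally subanalytic. For $z$ near $p$, the relation $\zeta\in E(z)$ is defined from this set by polynomial inequalities and by quantifiers over finitely many real variables, among them the coefficients of $h$. It is therefore globally subanalytic.

By the theorem of Comte, Lion and Rolin \cite{CLR} (see also \cite{CM}), the integral of a polynomial over the fibres of a bounded globally subanalytic family is a constructible function of the parameter. So the real and imaginary parts of the moments of $E(z)$ are constructible functions of $z$. Part (a) now follows from \eqref{det} and Theorem \ref{local}.

\emph{Part (b).} For small $t>0$, a globally subanalytic function of $t$ is a convergent Puiseux series with finitely many negative exponents. A constructible function of $t$ is then a polynomial in $\log t$ with such series as coefficients. Given $0<\varepsilon<1$, choose $R$ and $N$ by Theorem \ref{local}. Both determinants in \eqref{det} are positive, so
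\[
B^N_{E(\gamma(t))}(\gamma(t))\sim c_\varepsilon\,t^{-\alpha}\bigl(\log(1/t)\bigr)^{-m},\qquad c_\varepsilon>0,\quad\alpha\in\mathbb Q,\quad m\in\mathbb Z.
\]
The left side is comparable to $B_\Omega(\gamma(t))$, so $\alpha$ and $m$ do not depend on $\varepsilon$. The upper and lower limits of $t^\alpha(\log(1/t))^mB_\Omega(\gamma(t))$ lie in $[(1-\varepsilon)c_\varepsilon,(1+\varepsilon)c_\varepsilon]$. They are therefore finite and positive, and letting $\varepsilon\to0$ shows that their ratio is one.

The Levi form of $\log B^N_E$ at $z$ is a rational function of the moments and of $\xi,\bar\xi$. So the same argument applies to the metric. \qed

\subsection{Proof of Theorem \ref{squares}}
We use the following facts about the unit ball \cite[Sections 2.2 and 5.1]{Ru}. The function $\Delta^{1/2}$ satisfies the triangle inequality, and
\begin{equation}\label{ballfacts}
\sigma(x)\le2\Delta(x,y),\qquad|F(x)-F(y)|^2\le2\Delta(x,y).
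\end{equation}
If $\beta$ is the Carath\'eodory distance of the ball between $F(x)$ and $F(y)$, then $\cosh\beta=\Delta(x,y)/\sqrt{\sigma(x)\sigma(y)}$. Hence
\begin{equation}\label{beta}
\Delta(x,y)\le e^\beta\sqrt{\sigma(x)\sigma(y)},\qquad\sigma(x)\le4e^{2\beta}\sigma(y).
\end{equation}

\emph{Part (a).} We prove slightly more. If $N\geq d(n+k+1)$ and $T_2(z)\subset E\subset T_A(z)$, then
\begin{equation}\label{tent}
I_\Omega(J)\approx I^N_E(J)\quad\text{at }z,
\end{equation}
with constants depending only on $n,k,A$.

Let $a=F(z)$ and $\sigma=\sigma(z)$. Let $\varphi_a$ be the involution of the ball that exchanges $0$ and $a$. Then $\log|\varphi_a\circ F|$ is a competitor, and $1-\langle\varphi_a(u),a\rangle=\sigma/(1-\langle u,a\rangle)$. It follows that
\begin{equation}\label{intent}
\{g_z<-\log2\}\subset T_2(z).
\end{equation}
So $I_\Omega(J)\le4^{n+k}I_E^N(J)$ by Proposition \ref{green}.

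For the reverse inequality put
\begin{equation}\label{G}
G=10\Bigl(\frac{\langle F-a,a\rangle}{\sigma},\ \frac{F-a}{\sqrt\sigma}\Bigr).
\end{equation}
With $x=|G|/10$ we have
\[
1-|F|^2=\sigma-2\RE\langle F-a,a\rangle-|F-a|^2\geq\sigma(1-2x-x^2).
\]
Thus $|G|\geq10(\sqrt2-1)>4$ on $\partial\Omega$. Also $G(z)=0$, and $|G|\le10(A+2)$ on $T_A(z)$ by \eqref{ballfacts}. Lemma \ref{approx}(b) with $m=0$ completes the proof of \eqref{tent}.

\emph{Part (b).} Let $V_A(z)=\{\zeta\in T_A(z):\sigma(\zeta)\geq\sigma(z)/A\}$. We claim that every connected component of $V_A(z)$ has Bergman diameter at most $C_A$, uniformly in $z$.

Put $E=T_{9A}(z)$ and $N=d(n+2)$. For $\zeta\in V_A(z)$ the triangle inequality gives $T_2(\zeta)\subset E\subset T_{16A^2}(\zeta)$. By \eqref{tent} and \eqref{metric}, the Bergman metric is comparable on all of $V_A(z)$ to the Levi form of $\log B_E^N$. This form is the pullback of the Fubini--Study metric under the embedding $\Phi$ defined by an orthonormal basis of $\PP_N$ in $L^2(E)$.

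The set $V_A(z)$ is semialgebraic of bounded complexity. So any two points in one component are joined there by a semialgebraic arc of bounded complexity. The image of this arc under $\Phi$ also has bounded complexity, and hence bounded length by the Cauchy--Crofton formula; see \cite[Chapter 4]{YC} for these facts. This proves the claim.

Let $L(z,w)\geq0$ denote the logarithm in \eqref{dist}. The Bergman metric dominates the Carath\'eodory metric. So \eqref{beta} holds with $\beta\le l$ for any two points on a path of Bergman length $l$. This gives $L\le3\operatorname{dist}_B+\log4$. In particular the Bergman distance is complete.

For the opposite bound, let $\Theta_s$ be the flow of $\nabla\sigma$, which maps $\Omega$ into itself for $s\ge0$. Since $\nabla\sigma\ne0$ on $\partial\Omega$,
\[
\sigma(\Theta_sx)\approx\sigma(x)+s,\qquad|\Theta_sx-x|\le Cs\qquad(x\in\Omega,\ 0\le s\le2).
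\]
Choose a path $\Gamma$ from $z$ to $w$ with $s:=\sup_{\Gamma\times\Gamma}\Delta\le2\Lambda(z,w)$. Since $\Delta$ is Lipschitz, the connected set $\Theta_s\Gamma$ lies in $V_A(\Theta_sz)$ for a fixed $A$. Cut the flow line from $z$ to $\Theta_sz$ at the times $2^j\sigma(z)$, $j\geq0$. Each piece lies in some $V_A(x)$, again with a fixed $A$. Do the same for $w$. The claim then gives
\[
\operatorname{dist}_B(z,w)\le C\Bigl(1+\log\frac s{\sigma(z)}+\log\frac s{\sigma(w)}\Bigr)\le C'\bigl(1+L(z,w)\bigr),
\]
which proves \eqref{dist}.

For hyperbolicity we follow Balogh and Bonk \cite{BB}. Joining paths shows that $\Lambda(z,w)\le4\max\{\Lambda(z,x),\Lambda(x,w)\}$. For any four points this implies
\[
\Lambda_{12}\Lambda_{34}\le16\max\{\Lambda_{13}\Lambda_{24},\Lambda_{14}\Lambda_{23}\}.
\]
Indeed, if $\Lambda_{13}$ is the least of the four factors on the right, then $\Lambda_{12}\le4\Lambda_{23}$ and $\Lambda_{34}\le4\Lambda_{14}$. We also have $\Lambda(x,\cdot)\geq\sigma(x)$. Hence $L+\log4$, set to zero on the diagonal, is a metric satisfying Gromov's four-point condition. It embeds isometrically in a geodesic hyperbolic space \cite[Theorem 4.1]{BS}. By \eqref{dist}, the geodesic space $(\Omega,\operatorname{dist}_B)$ embeds quasi-isometrically in that space, and is therefore hyperbolic \cite[III.H.1.9]{BH}. \qed

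\section{Examples and applications}\label{examples}

\subsection{Example 1: Holomorphic preimages of convex domains}
Suppose that near $p$ the domain $\Omega$ has a defining function $\varrho\circ F$, where $F$ is holomorphic with values in $\C^M$ and $\varrho$ is smooth and convex. For $q\in\partial\Omega$ the function
\[
\sum_{j}\frac{\partial\varrho}{\partial w_j}(F(q))\,\bigl(F_j(\zeta)-F_j(q)\bigr)
\]
has negative real part on $\Omega$ near $p$. Its differential at $q$ is $\partial(\varrho\circ F)(q)\neq0$. After normalization these are support functions.

Theorems \ref{local} and \ref{arcs} therefore apply to all of Kohn's special domains of finite type,
\[
\RE z_n+\sum_{j=1}^M|f_j(z)|^2<0,
\]
with arbitrary holomorphic $f_j$ vanishing at the origin. For lineally convex domains the support functions can be taken affine.

\subsection{Example 2: Complex monomial balls}
Let $P_1,\dots,P_M$ be polynomials of degree at most $d$, not all constant, and let
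\[
\mathbb B(a,\mu)=\Bigl\{z\in\C^n:\sum_j|P_j(z)-P_j(a)|^2<\mu^2\Bigr\}.
\]
When the $P_j$ are monomials, these are the balls of \cite{NP20}. Apply Lemma \ref{approx}(b) with $G=(4/\mu)(P_j-P_j(a))_j$, $A=4$ and $m=k=0$. With $N=d(n+1)$ we obtain
\[
B^N_{\mathbb B(a,\mu)}(a)\le B_{\mathbb B(a,\mu)}(a)\le C_n\,B^N_{\mathbb B(a,\mu)}(a).
\]
This holds for every centre and radius, whether or not the ball is bounded. For bounded balls, Theorem \ref{squares}(a) gives a uniform estimate at every other point as well.

\subsection{Example 3: A domain of Herbort's type}
Let
\[
\Omega=\{z\in\C^3:|z_1|^6+|z_2|^6+|z_1z_2|^2+|z_3|^2<1\},
\]
a bounded version of the domain in \cite{He83}. It is pseudoconvex with real analytic boundary, and hence of finite type \cite{DF}. Its Bergman distance is Gromov hyperbolic by Theorem \ref{squares}(b).

\begin{proposition}\label{kob}
The Kobayashi distance of $\Omega$ is not Gromov hyperbolic. In particular it is not quasi-isometric to the Bergman distance.
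\end{proposition}

\begin{proof}
The Kobayashi distance is complete, since $\Omega$ is bounded and maps properly into a ball. For small $r>0$ and $64r^6\le s\le1/2$ put
\[
\gamma_1(s)=\bigl(\tfrac12s^{1/6},\ 2r^2s^{-1/6},\ \sqrt{1-r^4-s}\,\bigr).
\]
Let $\gamma_2$ be obtained by exchanging the first two coordinates. The same formulas map the complex disc $|s'-s|<s/4$ into $\Omega$, because there $|z_1|^6+|z_2|^6\le3s/64$ and $|z_1z_2|^2+|z_3|^2\le1-3s/4$. So both curves have Kobayashi speed at most $4$ in the parameter $\log s$.

The map $\pi(z)=(z_1z_2,z_3)$ sends $\Omega$ into the unit ball of $\C^2$, and $1-|\pi(\gamma_j(s))|^2=s$. By \eqref{beta}, with $\pi$ in place of $F$, the curves are quasi-geodesics with constants independent of $r$. They start at the same point and end in a fixed compact set.

Suppose that the distance were hyperbolic. By stability of quasi-geodesics \cite[III.H.1.7]{BH}, the point $x=\gamma_1(r^5)$ would be at distance less than $C$ from some $y=\gamma_2(s)$, with $C$ independent of $r$. Then $s\approx r^5$ by \eqref{beta}.

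Let $W$ be the Kobayashi ball of radius $C+1$ about $x$. An analytic disc in $\Omega$ centred within distance $C$ of $x$ lies in $W$ after restriction to the radius $\tanh1$. Hence the Kobayashi distance of $W$ between $x$ and $y$ is at most $C\coth1$. On $W$, the inequalities \eqref{ballfacts} and \eqref{beta} for $\pi$ give
\[
|z_1|^6<1-|\pi(z)|^2\le C'r^5,\qquad|z_1z_2-r^2|\le C'r^{5/2}.
\]
So $z_1\ne0$ on $W$ when $r$ is small, and $f=z_1/(C'r^5)^{1/6}$ maps $W$ into the punctured unit disc. The value $f(x)$ does not depend on $r$, whereas $f(y)\approx r^{1/3}\to0$. This contradicts the completeness of the hyperbolic metric of the punctured disc.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BB} Z. Balogh and M. Bonk, \emph{Gromov hyperbolicity and the Kobayashi metric on strictly pseudoconvex domains}, Comment. Math. Helv. 75 (2000).
\bibitem{BL} B. Berndtsson and L. Lempert, \emph{A proof of the Ohsawa--Takegoshi theorem with sharp estimates}, J. Math. Soc. Japan 68 (2016).
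\bibitem{Bl} Z. B\l ocki, \emph{The Bergman metric and the pluricomplex Green function}, Trans. Amer. Math. Soc. 357 (2005).
\bibitem{BSY} H. Boas, E. Straube and J. Yu, \emph{Boundary limits of the Bergman kernel and metric}, Michigan Math. J. 42 (1995).
\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).
\bibitem{BH} M. Bridson and A. Haefliger, \emph{Metric Spaces of Non-Positive Curvature}, Springer, 1999.
\bibitem{Ca87} D. Catlin, \emph{Subelliptic estimates for the $\bar\partial$-Neumann problem on pseudoconvex domains}, Ann. of Math. 126 (1987).
\bibitem{Ca89} D. Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. 200 (1989).
\bibitem{CD} Ph. Charpentier and Y. Dupain, \emph{Extremal bases, geometrically separated domains and applications}, Algebra i Analiz 26 (2014).
\bibitem{CL} B.-Y. Chen and H. Lee, \emph{Bergman kernel and complex singularity exponent}, Sci. China Ser. A 52 (2009).
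\bibitem{CM} R. Cluckers and D. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011).
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000).
\bibitem{DF} K. Diederich and J. E. Forn\ae ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. 107 (1978).
\bibitem{Fe} C. Fefferman, \emph{The Bergman kernel and biholomorphic mappings of pseudoconvex domains}, Invent. Math. 26 (1974).
\bibitem{Fi} M. Fiacchi, \emph{Gromov hyperbolicity of pseudoconvex finite type domains in $\C^2$}, Math. Ann. 382 (2022).
\bibitem{Gu} Q. Guan, \emph{A sharp effectiveness result of Demailly's strong openness conjecture}, Adv. Math. 348 (2019).
\bibitem{He83} G. Herbort, \emph{Logarithmic growth of the Bergman kernel for weakly pseudoconvex domains in $\C^3$ of finite type}, Manuscripta Math. 45 (1983).
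\bibitem{He99} G. Herbort, \emph{The Bergman metric on hyperconvex domains}, Math. Z. 232 (1999).
\bibitem{Ho} L. H\"ormander, \emph{$L^2$ estimates and existence theorems for the $\bar\partial$ operator}, Acta Math. 113 (1965).
\bibitem{Ka} J. Kamimoto, \emph{Newton polyhedra and the Bergman kernel}, Math. Z. 246 (2004).
\bibitem{KN} J. J. Kohn and L. Nirenberg, \emph{A pseudo-convex domain not admitting a holomorphic support function}, Math. Ann. 201 (1973).
\bibitem{Mc} J. McNeal, \emph{Estimates on the Bergman kernels of convex domains}, Adv. Math. 109 (1994).
\bibitem{NP14} A. Nagel and M. Pramanik, \emph{Diagonal estimates for Bergman kernels in monomial-type domains}, in Advances in Analysis: The Legacy of Elias M. Stein, Princeton Univ. Press, 2014.
\bibitem{NP20} A. Nagel and M. Pramanik, \emph{Bergman spaces under maps of monomial type}, arXiv preprint, 2020.
\bibitem{NRSW} A. Nagel, J.-P. Rosay, E. M. Stein and S. Wainger, \emph{Estimates for the Bergman and Szeg\H o kernels in $\C^2$}, Ann. of Math. 129 (1989).
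\bibitem{NPZ} N. Nikolov, P. Pflug and W. Zwonek, \emph{Estimates for invariant metrics on $\C$-convex domains}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{Ru} W. Rudin, \emph{Function Theory in the Unit Ball of $\C^n$}, Springer, 1980.
\bibitem{Sa} A. D. Sarkar, \emph{Gromov hyperbolicity, finite type, and subellipticity on $\C$-convex domains}, arXiv:2610.10445.
\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame Geometry with Application in Smooth Analysis}, Lecture Notes in Math. 1834, Springer, 2004.
\bibitem{Zi} A. Zimmer, \emph{Gromov hyperbolicity and the Kobayashi metric on convex domains of finite type}, Math. Ann. 365 (2016).
\end{thebibliography}

\end{document}
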